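\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GO}{\mathrm{G}/\mathrm{O}}
\newcommand{\op}[1]{\langle #1\rangle}

\title{Orbifolds, Pontryagin classes, and surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
State sum models are the orbifolds of the trivial defect topological quantum field theory. We prove that in even dimensions $n\geqslant 8$ they are homotopy invariants up to the first Pontryagin class and a finite ambiguity. In particular, if $M$ is a closed oriented smooth $n$-manifold with $H^4(M;\QQ)=0$, then all state sum models together distinguish only finitely many manifolds in the homotopy type of~$M$. Neither semisimplicity nor unitarity is assumed. The proof rests on a local-global principle that holds in every dimension $n\geqslant 8$: a state sum cannot tell an $E_8$-plumbing from a hyperbolic one, even after taking the product with an arbitrary manifold. Finite gauge theories violate both constraints. Hence, contrary to an expectation of Carqueville and L\"uders, passing from framed condensations to oriented theories yields more than Euler completed orbifolds.
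\end{abstract}

\tableofcontents

\section{Introduction}

State sum models are the most concrete topological quantum field theories. Finitely many labels and weights, subject to finitely many identities, are summed over a triangulation, and the result depends only on the underlying manifold. The models of \cite{FHK} in dimension two, of \cite{TV,BW} in dimension three and of \cite{CKY} in dimension four are of this kind, as are the gauge theories of \cite{DW,Yet}. In the language of \cite{CRS}, state sum models are the orbifolds of the trivial defect TQFT. A second way to build theories from the trivial one is the condensation completion of \cite{GJF}. It produces framed theories, from which oriented ones should be obtained as $\SO(n)$-homotopy fixed points.

Carqueville and L\"uders \cite{CL} proposed that the two constructions agree. They consider operations $T_G$, $I_G$ and $S_G$, which respectively view a $G$-dagger structure as a coherent fixed point structure, complete under idempotents, and strictify. For a pivotal 2-category $\mathcal B$ and $G=\SO(2)$ they obtain an equivalence
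\begin{equation}\label{eq:CL}
(S_G\circ I_G\circ T_G)(\mathcal B)\;\cong\;(\mathcal B_{\mathrm{orb}})_{\mathrm{eu}}
\end{equation}
with the Euler completed orbifold completion, and they expect analogues in all dimensions and for all tangential structures. For the trivial theory this predicts that every oriented condensation is a state sum model. The prediction can be tested without higher categories, by asking which manifold invariants state sums are able to compute.

Several limits on the strength of TQFTs are known. Semisimple theories in even dimensions are invariants of stable diffeomorphism \cite{Reu,RSP}. No TQFT detects homotopy spheres of dimension $4k-1$ that bound parallelizable manifolds \cite{GRW}. Novey \cite{Nov} shows that TQFTs of topological manifolds do not separate the 4-manifolds with forms $E_8\oplus E_8$ and $E_{16}$, nor their products with spheres. None of these results distinguishes state sums from finite gauge theories. Indeed, under finiteness hypotheses the latter are the strongest semisimple theories \cite{RSP}, and they can be coupled to any Pontryagin class.

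In this paper we show that state sums are much more constrained. Our main result, Theorem~\ref{thm:main}, concerns a closed connected oriented smooth manifold $M$ of even dimension $n\geqslant 8$ with arbitrary fundamental group. We exhibit a subgroup of finite index
\begin{equation}
K(M)\;\subset\;\ker\big(p_1\colon [M,\GO]\longrightarrow H^4(M;\QQ)\big)
\end{equation}
in the group of normal invariants with vanishing rational $p_1$. It has the following property. If $f_i\colon M_i\to M$, $i=1,2$, are orientation-preserving homotopy equivalences with normal invariants $\eta(f_i)$, then
\begin{equation}
\eta(f_1)-\eta(f_2)\in K(M)\quad\Longrightarrow\quad Z(M_1)=Z(M_2)\ \text{ for every state sum model } Z.
\end{equation}
A homotopy type often contains infinitely many manifolds which differ in their higher Pontryagin classes. The theorem says that all state sum models together sort these into finitely many classes.

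The mechanism is arithmetic. A state sum can be evaluated on singular spaces, and hence on the plumbing associated to any even symmetric matrix $Q$, with its boundary coned off. Finiteness of the set of labels forces the result to depend only on $\det Q$ and on $Q$ modulo some integer. But $E_8$ is congruent to a hyperbolic form modulo every integer. For $k\geqslant2$ and the Milnor manifold $M_{E_8}$ of dimension $4k$ this gives
\begin{equation}\label{eq:E8intro}
Z(N\times M_{E_8})\;=\;Z\big(N\times \#_4(S^{2k}\times S^{2k})\big)
\end{equation}
for every closed oriented $N$, and in fact a local form of this identity (Theorem~\ref{thm:E8}). A second use of the same arithmetic turns \eqref{eq:E8intro} into invariance under normal invariants pulled back from $S^{4k}$ (Proposition~\ref{prop:sphere}). An induction over the cells of $\Omega S^{4k+1}$ then reaches all rational classes in degree $4k$ (Proposition~\ref{prop:James}).

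Section~\ref{sec:examples} contains applications. In dimension $4k\geqslant8$, the invertible theory $\lambda^{\mathrm{signature}}$ is a state sum if and only if $\lambda^8=1$, in contrast to the Crane--Yetter models in dimension four. In every dimension $n\geqslant8$ there is a finite gauge theory which is not a state sum, even after multiplication by an arbitrary invertible theory. This rules out \eqref{eq:CL} in those dimensions, in the sense explained in Remark~\ref{rem:CL}.

We use the method of Reutter and Schommer-Pries \cite{Reu,RSP} to pass from semisimplicity to stable diffeomorphism, together with Kreck's modified surgery \cite{Kre}. That finite-dimensional representations can miss the signature for congruence reasons goes back to Deligne \cite{Del}. A relation between semisimple higher categories and the surgery exact sequence has been announced in lectures of Johnson-Freyd and Reutter, on which we do not rely.

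We leave three questions open. We prove \eqref{eq:E8intro} in all dimensions, but the homotopy invariance theorem only in even ones. We do not decide whether the condition on $p_1$ is necessary. Finally, we do not determine the largest possible group $K(M)$.

\medskip\noindent
\textbf{Conventions.} We work over $\CC$. Manifolds are compact and oriented unless stated otherwise, and smooth manifolds carry their Whitehead PL structure. For a closed connected manifold $\Sigma$ we write $\Sigma^\circ$ for the complement of an open disc and $\overline\Sigma$ for the opposite orientation. A map is $m$-connected if its homotopy fibres are $(m-1)$-connected.

\section{State sums and their local operators}

In this section we fix the notion of state sum model and observe that it extends to singular spaces. We then show that its algebras of local operators are automatically semisimple, and that certain manifolds define invertible operators.

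\subsection{State sums on singular spaces}

An \emph{ordered complex} is a finite simplicial complex with a total order on its vertices. We view it as a semisimplicial set.

\begin{definition}\label{def:statesum}
Let $\mathcal A$ be a semisimplicial set consisting of finite sets $\mathcal A_0,\dots,\mathcal A_n$, with weight functions $w\colon\mathcal A_j\to\CC$ for $j<n$ and $w_\pm\colon\mathcal A_n\to\CC$. A \emph{colouring} of an ordered complex $K$ is a semisimplicial map $K\to\mathcal A$. Suppose that the $n$-simplices of $K$ are oriented, and that $c$ is a colouring of a subcomplex $L$ of dimension less than $n$. The associated \emph{amplitude} is
\begin{equation}
Z(K,L;c)=\sum_{\substack{\varphi\colon K\to\mathcal A\\ \varphi|_L=c}}\ \prod_{\substack{\tau\notin L\\ \dim\tau<n}}w(\varphi(\tau))\prod_{\dim\sigma=n}w_{\pm}(\varphi(\sigma)),
\end{equation}
where the sign records whether the orientation of $\sigma$ agrees with the order of its vertices. These data form an \emph{$n$-dimensional state sum model} if $Z(K,\partial K;c)=Z(K',\partial K';c)$ for all $c$ whenever $K$ and $K'$ are ordered triangulations of the oriented $n$-ball with the same semisimplicial boundary.
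\end{definition}

\begin{remark}
By the relative form of Pachner's theorem \cite{Cas}, the last condition amounts to the finitely many identities attached to ordered Pachner moves. These are the defining conditions of an orbifold datum \cite{CRS} in the trivial defect TQFT, written in bases. Euler completion is built into the weights. For instance, rescaling the weights of $j$-simplices by $\mu^{(-1)^j}$ multiplies the invariant of a closed manifold $M$ by $\mu^{\chi(M)}$.
\end{remark}

Amplitudes glue. If $K$ is the union of subcomplexes $K_1$ and $K_2$ which meet in a subcomplex $P$ of dimension less than $n$, then
\begin{equation}\label{eq:glue}
Z(K,\varnothing)=\sum_{c\colon P\to\mathcal A}w(c)\,Z(K_1,P;c)\,Z(K_2,P;c),\qquad w(c):=\prod_{\tau\in P}w(c(\tau)),
\end{equation}
and similarly in the presence of a coloured subcomplex $L$. Here $P$ need not be a manifold.

\begin{lemma}\label{lem:singular}
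Let $K$ be the union of its $n$-simplices, and assume that $|K|\setminus|L|$ is an oriented PL $n$-manifold without boundary. Then $Z(K,L;c)$ depends only on the semisimplicial set $L$, on $c$, and on the oriented PL homeomorphism type of $|K|$ relative to $|L|$.
\end{lemma}

\begin{proof}
Two triangulations which agree on $L$ are related by stellar subdivisions at simplices $\tau\notin L$ and their inverses \cite[Theorem~3.2.B]{TV}. The star of such a $\tau$ is an $n$-ball whose interior is disjoint from $|L|$, and the move retriangulates it relative to its boundary. By \eqref{eq:glue} the amplitude does not change.

Two vertex orders which agree on the edges of $L$ are related by transpositions of consecutive vertices $u,v$ that do not span an edge of $L$. Such a transposition either does not affect the semisimplicial set, or affects it only in the interior of the star of the edge $uv$. This star is again a ball.
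\end{proof}

By the usual argument \cite{TV,CRS}, a state sum model defines an oriented TQFT, which we also denote by $Z$. The state space $Z(Y)$ is the image of the idempotent associated to $Y\times[0,1]$ on the space of functions on colourings of $Y$. The vector $Z(W)\in Z(\partial W)$ is the amplitude of $W$.

\subsection{Local operators}

Let $d\geqslant2$, and let $N$ be a closed manifold of dimension $n-d$. Then $Z(N\times-)$ is a $d$-dimensional TQFT, so
\[
C_N:=Z(N\times S^{d-1})
\]
is a commutative Frobenius algebra. We denote its counit by $\varepsilon$. A closed connected $d$-manifold $\Sigma$ defines an element
\[
\op{\Sigma}:=Z(N\times\Sigma^\circ)\in C_N ,
\]
and we have $\op{S^d}=1$ and $\op{\Sigma\#\Sigma'}=\op{\Sigma}\op{\Sigma'}$. For $n=2$ the following is a classical result of \cite{FHK}.

\begin{proposition}\label{prop:ss}
For every state sum model, the algebra $C_N$ is semisimple.
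\end{proposition}

\begin{proof}
Let $u\in C_N$. The number $\varepsilon(u^j)$ is obtained from $N\times S^d$ by removing $j$ copies of $N\times D^d$ and inserting $u$ in each of them. View $S^d$ as an open book with binding $S^{d-2}$ and page $D^{d-1}$, and cut it along $j$ pages into $j$ lunes which contain one disc each.

Triangulate the product of $N$ with one punctured lune so that its two pages are identically triangulated full subcomplexes, and no edge joins their interiors. Order the vertices of the binding first, then those of the pages in the same way on both, and then the rest. For $j\geqslant3$ we can glue $j$ copies cyclically, and \eqref{eq:glue} gives
\[
\varepsilon(u^j)=\sum_c w(c)\operatorname{tr}\big(T_c^{\,j}\big).
\]
Here $c$ runs over the colourings of $N\times S^{d-2}$. The matrix $T_c$ is indexed by the extensions of $c$ to $N\times D^{d-1}$, and it does not depend on $j$. Hence the sequence $(\varepsilon(u^j))_{j\geqslant3}$ is a linear combination of geometric sequences.

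Suppose that $C_N$ has a local factor which is not a field. Let $e$ be its unit and $\nu\neq0$ an element of its socle. Then $\nu^2=0$, and $\varepsilon(\nu)\neq0$ because the Frobenius form is nondegenerate. For $u=e+\nu$ we find $\varepsilon(u^j)=\varepsilon(e)+j\,\varepsilon(\nu)$, which is not a combination of geometric sequences.
\end{proof}

We will repeatedly use that an element $h$ of a finite-dimensional algebra is invertible if and only if $1$ is a linear combination of the powers $h^j$ with $j\geqslant1$. Part (ii) of the next result follows the argument of \cite{Reu,RSP}.

\begin{proposition}\label{prop:inv}
For every state sum model and every $N$ the following hold.
\begin{enumerate}
\item[(i)] If $F\subset S^d$ is a closed connected hypersurface, then $\op{S^1\times F}$ is invertible. In particular $\op{T^d}$ is invertible, where $T^d$ is the torus.
\item[(ii)] If $d=2a$ with $a\geqslant2$, then $\op{S^a\times S^a}$ is invertible.
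\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Proposition~\ref{prop:ss} it suffices to show that $\varepsilon(e\op{S^1\times F})\neq0$ for each primitive idempotent $e\in C_N$. Inserting $e$ into $N\times F\times[0,1]$ gives an idempotent operator on $Z(N\times F)$, and the number in question is its trace. So we only need this operator to be nonzero. This holds because cutting $S^d$ along $F$ exhibits $\varepsilon(e)\neq0$ as one of its matrix coefficients. The torus $T^{d-1}$ embeds in $S^d$.

(ii) Apply (i) to $N\times S^{a-1}$ in place of $N$, and to $X=S^1\times S^a$. We obtain a relation
\[
Z(N\times S^{a-1}\times D^{a+1})=\sum_{j\geqslant1}c_j\,Z\big(N\times S^{a-1}\times(\#_jX)^\circ\big).
\]
Glue in the product of $N$ with a punctured copy of $D^a\times S^a$. This turns $S^{a-1}\times(\#_jX)^\circ$ into the punctured boundary of $D^a\times(\#_jX)^\circ$. The latter manifold is a boundary connected sum of $j$ copies each of $S^1\times D^{2a}$ and $S^a\times D^{a+1}$. The relation therefore becomes
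\[
1=\sum_{j\geqslant1} c_j\big(\op{S^1\times S^{2a-1}}\op{S^a\times S^a}\big)^j . \qedhere
\]
\end{proof}

\section{A local-global principle}

In this section we prove the local form of \eqref{eq:E8intro}. We first isolate the arithmetic input, which will be needed a second time in Section~\ref{sec:homotopy}.

\subsection{Invariant functions of quadratic forms}

Fix an even number $g\geqslant2$. Let $\Lambda$ be the lattice of symmetric integer $g\times g$ matrices with even diagonal entries. The group $\SL_g(\ZZ)$ acts on it by $Q\mapsto A^{\mathsf T}QA$. Let $Q_0\in\Lambda$ be the sum of $g/2$ hyperbolic planes.

\begin{lemma}\label{lem:arith}
Let $F\colon\Lambda\to\CC$ be $\SL_g(\ZZ)$-invariant, and assume that its translates span a finite-dimensional vector space. Then $F(Q)=F(Q_0)$ for every unimodular $Q\in\Lambda$.
\end{lemma}

\begin{proof}
Decompose the span of the translates into generalized eigenspaces of $\Lambda$. This writes $F$ uniquely as a finite sum $\sum_\psi\psi\cdot p_\psi$, where the $\psi\colon\Lambda\to\CC^\times$ are distinct characters and the $p_\psi$ are nonzero polynomials. By uniqueness, $\SL_g(\ZZ)$ permutes the summands. Hence a subgroup $\Gamma$ of finite index fixes every $\psi$ and every $p_\psi$.

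The group $\Gamma$ is Zariski dense in $\SL_g(\CC)$, and $\Lambda\otimes\CC$ is a nontrivial irreducible representation. So the elements $\gamma Q-Q$ with $\gamma\in\Gamma$ and $Q\in\Lambda$ generate a subgroup of finite index in $\Lambda$. Thus there is $q\geqslant1$ such that every $\psi$ is trivial on $q\Lambda$. Moreover every $p_\psi$ is invariant under $\SL_g(\CC)$, which acts transitively on the complex symmetric matrices of a given nonzero determinant. We conclude that
\begin{equation}\label{eq:congruence}
F(Q)=F(Q')\quad\text{if}\quad \det Q=\det Q'\neq0\ \text{ and }\ Q-Q'\in q\Lambda .
\end{equation}

Now let $Q$ be unimodular. Its signature is divisible by $8$, so $\det Q=(-1)^{g/2}=\det Q_0$. Over the $p$-adic integers $\ZZ_p$, including $p=2$, even unimodular forms are classified by their rank and their determinant modulo squares \cite[\S\S92--93]{OM}. Hence $Q=A_p^{\mathsf T}Q_0A_p$ with $A_p\in\operatorname{GL}_g(\ZZ_p)$, and necessarily $\det A_p=\pm1$. Since $Q_0$ has an isometry of determinant $-1$, we may assume $\det A_p=1$. The map $\SL_g(\ZZ)\to\SL_g(\ZZ/2q)$ is onto, so there is $A\in\SL_g(\ZZ)$ with $Q\equiv A^{\mathsf T}Q_0A$ modulo $2q$. Then \eqref{eq:congruence} gives $F(Q)=F(A^{\mathsf T}Q_0A)=F(Q_0)$.
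\end{proof}

\subsection{The $E_8$-relation}

Let $k\geqslant2$. For $Q\in\Lambda$, let $W_Q$ be the parallelizable handlebody with intersection form $Q$. It is obtained by attaching $g$ handles of index $2k$ to $D^{4k}$ along a framed link with linking matrix $Q$, where each framing is a multiple of the clutching function of $TS^{2k}$. By \cite{Wal}, its oriented diffeomorphism type depends only on the isometry class of $Q$. If $Q$ is unimodular, then $\partial W_Q$ is a homotopy sphere and hence a PL sphere. Coning it off gives a closed PL manifold $M_Q$. In particular $M_{Q_0}=\#_{g/2}(S^{2k}\times S^{2k})$.

\begin{theorem}\label{thm:E8}
Let $Z$ be a state sum model of dimension $n\geqslant4k\geqslant8$, and let $N$ be a closed PL manifold of dimension $n-4k$. For every unimodular $Q\in\Lambda$ we have
\[
\op{M_Q}=\op{S^{2k}\times S^{2k}}^{g/2}\quad\text{in } C_N .
\]
\end{theorem}

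\begin{proof}
For arbitrary $Q\in\Lambda$, let $\widehat W_Q$ be the union of $W_Q$ with the cone on its boundary, and let $*$ be the cone point. Choose a simplex $D$ of dimension $4k$ in the interior of $W_Q$, and set
\[
K_Q=N\times(\widehat W_Q\setminus\operatorname{int}D).
\]
Fix an ordered triangulation of $N$, the product triangulations of $N\times\partial D$ and $N\times\{*\}$, and a colouring $c$ of $N\times\partial D$. Define $F(Q)=Z(K_Q,N\times\partial D;c)$.

The complement of $N\times(\partial D\sqcup\{*\})$ in $K_Q$ is a manifold. We apply Lemma~\ref{lem:singular} to each colouring of $N\times\{*\}$ and take the weighted sum. It follows that $F(Q)$ depends only on the oriented PL type of $W_Q$. Thus $F$ is $\SL_g(\ZZ)$-invariant. If $Q$ is unimodular, then $K_Q=N\times M_Q^\circ$, so $F(Q)$ is the coefficient of $\op{M_Q}$ at $c$. By Lemma~\ref{lem:arith} it remains to show that the translates of $F$ span a finite-dimensional space.

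Let $P$ be the boundary connected sum of $g$ copies of $S^{2k-1}\times D^{2k}$. Joining the attaching regions of the handles of $W_Q$ by thickened arcs gives an embedding of $P$ in $\partial D^{4k}$. Write $X_Q$ for the disc $D^{4k}$ with this copy of $P$ marked on its boundary, and take $D$ inside it.

Next, given $Q'\in\Lambda$, place the framed link of $W_{Q'}$ in a small ball in $P$ that is disjoint from the $g$ core spheres. Form its componentwise connected sum with the framed core spheres. Let $Y_{Q'}$ be obtained from $P\times[0,1]$ by attaching handles along the resulting framed link in $P\times\{1\}$. Linking numbers and framings add under this connected sum, so by \cite{Wal} we have
\[
W_{Q+Q'}\;\cong\;X_Q\cup_PY_{Q'} .
\]

Consequently $\widehat W_{Q+Q'}$ is the union of two polyhedra, one depending only on $Q$ and the other only on $Q'$. They meet in the fixed polyhedron $\widehat P=P\cup\operatorname{cone}(\partial P)$. Fix an ordered triangulation of $\widehat P$, extend it to both sides as a full subcomplex whose vertices come first, and take product triangulations with $N$. Then \eqref{eq:glue} gives
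\[
F(Q+Q')=\sum_{c'}x_{c'}(Q)\,y_{c'}(Q')
\]
for certain functions $x_{c'},y_{c'}$, where $c'$ runs over the finite set of colourings of $N\times\widehat P$.
\end{proof}

\begin{remark}
The proof uses more than the TQFT associated to $Z$, because it passes through spaces that are singular along $N\times\{*\}$. It fails for $k=1$, since links in $S^3$ are not determined by their linking matrices.
\end{remark}

\section{Homotopy invariance}\label{sec:homotopy}

In this section $n=2m\geqslant8$, and manifolds are smooth. We first evaluate state sums on normal maps. We then show that they are insensitive to certain normal invariants pulled back from spheres, and extend this to loop spaces of spheres.

\subsection{Evaluation on normal maps}

Let $Z$ be a state sum model. By Proposition~\ref{prop:ss}, its TQFT is a direct sum of TQFTs $Z_e$ indexed by the primitive idempotents $e\in Z(S^{n-1})$, see \cite{Saw}. By Proposition~\ref{prop:inv}\,(ii), connected sum with $S^m\times S^m$ acts on $Z_e$ by a nonzero scalar $x_e$. Choose $y_e$ with $y_e^{2(-1)^m}x_e=1$, and set
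\[
Z'_e(W)=y_e^{\chi(W)}Z_e(W).
\]
This is again a TQFT, because closed $(n-1)$-manifolds have Euler characteristic zero. We call the $Z'_e$ the \emph{normalized summands} of $Z$. For closed connected $M$ we have
\begin{equation}\label{eq:summands}
Z(M)=\sum_e y_e^{-\chi(M)}Z'_e(M).
\end{equation}
Proposition~\ref{prop:inv} and Theorem~\ref{thm:E8} pass to the normalized summands. For the theorem, note that $M_Q$ and $M_{Q_0}$ have the same Euler characteristic.

Until the end of Section~\ref{sec:James} we fix a normalized summand and call it $Z'$. We form $C_N$ and $\op{\Sigma}$ with respect to $Z'$. By construction,
\begin{equation}\label{eq:stable}
Z'\big(W\#(S^m\times S^m)\big)=Z'(W).
\end{equation}

Let $B$ be a finite connected complex with an oriented stable vector bundle $\xi$. A \emph{normal map} $W\to B$ is a map together with an oriented identification of the pullback of $\xi$ with the stable normal bundle of $W$. Surgery in the interior makes a normal map $m$-connected if $\dim W=2m$, and $(m-1)$-connected if $\dim W=2m-1$. We use the following result of Kreck \cite[Theorem~2]{Kre}. If two $m$-connected normal maps from $2m$-manifolds agree on the boundary and are normally bordant relative to it, then their sources become diffeomorphic relative to the boundary after connected sums with copies of $S^m\times S^m$.

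By \eqref{eq:stable} we may therefore define
\[
Z'(W\to B)\in Z'(\partial W)
\]
to be the vector of any $m$-connected normal map that is normally bordant to $W\to B$ relative to the boundary. It is unchanged by homotopies of the normal map and by equivalences of $(B,\xi)$. We will often use that $m$-connected maps are closed under composition and homotopy pushout. In particular, if $W'\to W$ is $m$-connected and the identity on the boundary, then so is the induced map after gluing any manifold to both sides.

Recall that degree one normal maps to a closed manifold $M$ are classified by their normal invariants in $[M,\GO]$, see \cite[II.4]{Bro}. For connected $M$ and $\eta\in[M,\GO]$, we denote by $h\colon M_\eta\to M$ an $m$-connected normal map with invariant $\eta$. We use the Whitney sum structure on $\GO$, for which the composite $(M_\eta)_{h^*\eta'}\to M_\eta\to M$ has invariant $\eta+\eta'$. Hence
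\begin{equation}\label{eq:compose}
Z'(M_{\eta+\eta'})=Z'\big((M_\eta)_{h^*\eta'}\big).
\end{equation}
Similarly, a class $\eta\in[X/\partial X,\GO]$ on a connected manifold with boundary gives an $m$-connected normal map $X_\eta\to X$ which is the identity on the boundary.

\begin{definition}
Let $Y$ be a space. A class $\eta\in[Y,\GO]$ is \emph{invisible} if $Z'(M_{f^*\eta})=Z'(M)$ for all closed connected $n$-manifolds $M$ and all maps $f\colon M\to Y$.
\end{definition}

\begin{lemma}\label{lem:subgroup}
The invisible classes form a subgroup of $[Y,\GO]$, and pullbacks of invisible classes are invisible.
\end{lemma}

\begin{proof}
The claim about pullbacks holds by definition. If $\eta'$ is invisible and $\eta$ is arbitrary, then \eqref{eq:compose} gives $Z'(M_{f^*\eta+f^*\eta'})=Z'(M_{f^*\eta})$. Taking $\eta$ invisible gives closure under sums, and taking $\eta=-\eta'$ gives closure under inverses.
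\end{proof}

\subsection{Normal invariants on spheres}

For each $k\geqslant2$, choose a sum $Q_k$ of copies of $E_8$ such that $\partial W_{Q_k}$ is diffeomorphic to $S^{4k-1}$. This is possible by \cite{KM}, and it makes $M_{Q_k}$ a smooth manifold. A framing of $W_{Q_k}$ turns the collapse map $\overline M_{Q_k}\to S^{4k}$ into a degree one normal map. Let
\[
\zeta_k\in\pi_{4k}(\GO)
\]
be its normal invariant. The signature theorem shows that $p_k(\zeta_k)\neq0$.

To study $\zeta_k$ we need a second family parametrized by the lattice $\Lambda$, where now $g$ is the rank of $Q_k$. Let $R$ be the wedge of $g$ copies of $S^{2k}$. A \emph{filling} is a closed connected stably framed $4k$-manifold $\Sigma$ which is framed null-bordant, together with a map $u\colon\Sigma^\circ\to R$. Two fillings are \emph{equivalent} if, after a homotopy, they agree on the boundary sphere and are framed bordant over $R$ relative to it. The \emph{form} of a filling is the pairing
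\[
(a,b)\longmapsto (u^*a\cup u^*b)[\Sigma]\qquad\text{on } H^{2k}(R)=\ZZ^g,
\]
where we identify $H^{2k}(\Sigma^\circ)$ with $H^{2k}(\Sigma)$. Forms add under boundary connected sum.

\begin{lemma}\label{lem:fillings}
Taking forms is a bijection from equivalence classes of fillings to $\Lambda$.
\end{lemma}

\begin{proof}
By the Pontryagin--Thom construction, a filling amounts to a map $\gamma\colon S^{4k-1}\to R$ together with a stable null-homotopy of it. Equivalence classes thus form the relative homotopy group $\pi_{4k}(\Omega^\infty\Sigma^\infty R,R)$. The metastable EHP sequence \cite{Mil} identifies this with the bottom homotopy group of $(R\wedge R)_{h\ZZ/2}$. As $2k$ is even, that group is the symmetric square of $\pi_{2k}(R)=\ZZ^g$. The boundary map sends a product $\iota_i\iota_j$ of basis elements to the Whitehead product $\pm[\iota_i,\iota_j]$.

The form of a filling is the cup product form of the mapping cone of $\gamma$. For $\gamma=[\iota_i,\iota_j]$ this is $\pm(E_{ij}+E_{ji})$ in terms of matrix units, also when $i=j$. These matrices are a basis of $\Lambda$.
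\end{proof}

\begin{proposition}\label{prop:sphere}
The class $\zeta_k$ is invisible for every $k\geqslant2$.
\end{proposition}

\begin{proof}
We may assume $4k\leqslant n$. Let $N$ be a closed connected manifold of dimension $n-4k$, and write
\[
\kappa_N=Z'\big(N\times\overline W_{Q_k}\to N\times D^{4k}\big)\in C_N .
\]
We will show that $\kappa_N=1$. This proves the proposition. Indeed, a map $f\colon M\to S^{4k}$ is homotopic to the collapse map of a framed submanifold. The normal map with invariant $f^*\zeta_k$ replaces the tube $N\times D^{4k}$ around each component $N$ by $N\times\overline W_{Q_k}$. Performing surgery inside these pieces gives $M_{f^*\zeta_k}$. So $Z'(M_{f^*\zeta_k})$ is computed from $Z'(M)$ by replacing each vector $1\in C_N$ by $\kappa_N$.

\medskip\noindent
Step I: We define a function on $\Lambda$. Equip $B=N\times R$ with the pullback of the stable normal bundle of $N$. For a filling $(\Sigma,u)$ with form $Q$, set
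\[
F(Q)=Z'\big(N\times\Sigma^\circ\xrightarrow{\ \mathrm{id}\times u\ }B\big)\in C_N .
\]
This is well defined by Lemma~\ref{lem:fillings}. It is $\SL_g(\ZZ)$-invariant, because every element of $\SL_g(\ZZ)$ is induced by a self-equivalence of $R$.

\medskip\noindent
Step II: The translates of $F$ span a finite-dimensional space. Consider the normal map $N\times D^{4k-1}\to B$ which sends the disc to the base point of $R$. By interior surgery we turn it into an $(m-1)$-connected normal map $P\to B$. Let $U$ be the trace of these surgeries.

Let $\Sigma,\Sigma'$ be fillings with forms $Q,Q'$, whose maps are constant on a boundary hemisphere. Their boundary connected sum along these hemispheres has form $Q+Q'$. Its product with $N$ is normally bordant, relative to the boundary, to
\[
\big(N\times\Sigma^\circ\cup U\big)\cup_P\big(\overline U\cup N\times\Sigma'^\circ\big).
\]
Make each half $m$-connected over $B$ by interior surgery, and call the results $A_Q$ and $A'_{Q'}$. The homotopy fibre of $A_Q\cup_PA'_{Q'}\to B$ is a homotopy pushout of two $(m-1)$-connected spaces along an $(m-2)$-connected one. It is therefore $(m-1)$-connected, and $F(Q+Q')=Z'(A_Q\cup_PA'_{Q'})$.

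Up to orientation, each half has the boundary $P\cup(N\times D^{4k-1})$, which does not depend on $Q$ or $Q'$. Gluing the halves along $P$ is effected by a fixed bordism. Hence $F(Q+Q')$ is a fixed bilinear function of the vectors $Z'(A_Q)$ and $Z'(A'_{Q'})$. These lie in fixed finite-dimensional spaces, which proves the claim.

\medskip\noindent
Step III: Applying Lemma~\ref{lem:arith} to the coordinates of $F$ gives $F(Q_k)=F(Q_0)$. We compute both sides.

The form $Q_0$ belongs to the filling $\Sigma=M_{Q_0}$, with a null-bordant framing and a homotopy equivalence $u$. No surgery is needed, so $F(Q_0)=\op{M_{Q_0}}$.

For $Q_k$ take $\Sigma=M_{Q_k}\#\overline M_{Q_k}$, framed as the boundary of $W_{Q_k}\times[0,1]$. Let $u\colon\Sigma^\circ\to M_{Q_k}^\circ\simeq R$ collapse the second summand. This filling has form $Q_k$. The map $u$ is the identity outside the preimage of a disc, and over that disc it is $\overline W_{Q_k}\to D^{4k}$. We can thus perform all surgeries on $N\times\Sigma^\circ$ inside $N\times\overline W_{Q_k}$, and we obtain $F(Q_k)=\op{M_{Q_k}}\,\kappa_N$.

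Altogether $\op{M_{Q_k}}\,\kappa_N=\op{M_{Q_0}}$. By Theorem~\ref{thm:E8} we have $\op{M_{Q_k}}=\op{M_{Q_0}}$, and this element is invertible by Proposition~\ref{prop:inv}\,(ii). Hence $\kappa_N=1$.
\end{proof}

\subsection{Normal invariants on loop spaces}\label{sec:James}

A rational class in degree $4k$ can only be pulled back from $S^{4k}$ if its square vanishes. To reach all classes we use the James construction $J=J(S^{4k})\simeq\Omega S^{4k+1}$, see \cite{Jam}. It is the free topological monoid on the pointed space $S^{4k}$. It is filtered by the images $J_j$ of the multiplication maps $(S^{4k})^j\to J$. The space $J_j$ is obtained from $J_{j-1}$ by attaching a single cell of dimension $4kj$, onto which the top cell of $(S^{4k})^j$ maps homeomorphically.

Since $\GO$ is an infinite loop space, $\zeta_k$ extends multiplicatively to a class
\[
\eta_k\in[J,\GO].
\]
Its pullback to $(S^{4k})^j$ is the sum of the pullbacks of $\zeta_k$ along the $j$ projections.

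\begin{proposition}\label{prop:James}
The class $\eta_k$ is invisible for every $k\geqslant2$.
\end{proposition}

\begin{proof}
A map from a closed manifold to $J$ lands in some $J_j$. We show by induction on $j$ that the restriction $\eta$ of $\eta_k$ to $J_j$ is invisible. For $j=1$ this is Proposition~\ref{prop:sphere}.

Let $j\geqslant2$ and $d=4kj$. Collapsing the $(4k-1)$-skeleton of $T^{4k}$ in each factor gives a map
\[
t\colon T^d=(T^{4k})^j\longrightarrow(S^{4k})^j\longrightarrow J_j .
\]
It identifies the open top cells of $T^d$ and $J_j$. Let $D$ be a closed disc in this cell, and trivialize $\eta$ over $D$. The class $t^*\eta$ is a sum of pullbacks of $\zeta_k$, so it is invisible by Lemma~\ref{lem:subgroup}.

Let $f\colon M\to J_j$ be given. By transversality we may assume that $f^{-1}(D)=N\times D$ for a closed manifold $N$, and that $f$ is the projection there. Let $X=M\setminus(N\times\operatorname{int}D)$, which is connected. The trivialization over $D$ turns $f^*\eta|_X$ into a class $\beta\in[X/\partial X,\GO]$. For a closed connected $d$-manifold $\Sigma$, write
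\[
M[\Sigma]=X\cup(N\times\Sigma^\circ),
\]
and let $\beta[\Sigma]\in[M[\Sigma],\GO]$ be the extension of $\beta$ by zero. We can take $M[\Sigma]_{\beta[\Sigma]}=X_\beta\cup(N\times\Sigma^\circ)$. For $\Sigma=S^d$ we recover $M$ and $f^*\eta$.

Now take $\Sigma=T^d$ with $\Sigma^\circ=T^d\setminus\operatorname{int}D$, oriented compatibly with $X$. The maps $f|_X$ and $t\circ\mathrm{pr}\colon N\times\Sigma^\circ\to J_j$ agree on $N\times\partial D$. They combine to a map
\[
f'\colon M[T^d]\longrightarrow J_j\setminus\operatorname{int}D\simeq J_{j-1}.
\]
By induction $f'^*\eta$ is invisible. Let $\tau\colon M[T^d]\to T^d$ be the projection on $N\times\Sigma^\circ$, extended by any map $X\to D$. The class $f'^*\eta$ is trivialized along $N\times\partial D$. It is therefore the sum of the extensions by zero of its restrictions to the two sides, that is,
\[
f'^*\eta=\beta[T^d]+\tau^*t^*\eta .
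\]
By Lemma~\ref{lem:subgroup}, the class $\beta[T^d]$ is invisible. So are the classes $\beta[\#_iT^d]$ for all $i\geqslant1$, which are pulled back from it along the maps that collapse $i-1$ summands. Hence
\[
Z'\big(X_\beta\cup N\times(\#_iT^d)^\circ\big)=Z'\big(X\cup N\times(\#_iT^d)^\circ\big)\qquad\text{for all } i\geqslant1 .
\]
In other words, the linear functionals on $C_N$ defined by $X_\beta$ and by $X$ agree on all positive powers of $\op{T^d}$. By Proposition~\ref{prop:inv}\,(i) they also agree on $1$. This says that $Z'(M_{f^*\eta})=Z'(M)$.
\end{proof}

\subsection{The main theorem}

For a closed manifold $M$, let $K(M)\subset[M,\GO]$ be the subgroup generated by the classes $f^*\eta_k$ for all $k\geqslant2$ and all maps $f\colon M\to\Omega S^{4k+1}$. This definition does not involve a state sum.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented smooth manifold of even dimension $n\geqslant8$.
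\begin{enumerate}
\item[(i)] The group $K(M)$ has finite index in the kernel of $p_1\colon[M,\GO]\to H^4(M;\QQ)$.
\item[(ii)] Let $f_i\colon M_i\to M$, $i=1,2$, be orientation-preserving homotopy equivalences whose normal invariants differ by an element of $K(M)$. Then $Z(M_1)=Z(M_2)$ for every $n$-dimensional state sum model $Z$.
\item[(iii)] Consider the closed smooth manifolds which admit an orientation-preserving homotopy equivalence to $M$ that preserves the rational class $p_1$. They fall into finitely many classes, on each of which every state sum model is constant. If $H^4(M;\QQ)=0$, this applies to the entire oriented homotopy type of $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The abelian group $[M,\GO]$ is finitely generated. The Pontryagin character identifies its rationalization with $\bigoplus_{k\geqslant1}H^{4k}(M;\QQ)$. The sphere $S^{4k+1}$ is rationally an Eilenberg--MacLane space, so
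\[
[M,\Omega S^{4k+1}]\longrightarrow H^{4k}(M;\ZZ)
\]
has finite cokernel. The Pontryagin character of $\eta_k$ vanishes below degree $4k$ and is nonzero in degree $4k$. By descending induction on $k$, the rationalization of $K(M)$ is $\bigoplus_{k\geqslant2}H^{4k}(M;\QQ)$. This is the rationalization of the kernel of $p_1$.

(ii) Homotopy equivalences are $m$-connected, so we may take $M_{\eta(f_i)}=M_i$. Let $Z'$ be a normalized summand of $Z$. By Lemma~\ref{lem:subgroup} and Proposition~\ref{prop:James}, every element of $K(M)$ is invisible for $Z'$. Then \eqref{eq:compose} gives $Z'(M_1)=Z'(M_2)$. As $\chi(M_1)=\chi(M_2)$, the claim follows from \eqref{eq:summands}.

(iii) The vector bundle underlying the normal invariant of a homotopy equivalence is the difference of the two stable normal bundles. If the equivalence preserves the rational class $p_1$, its normal invariant therefore lies in the kernel in (i). Now apply (ii).
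\end{proof}

\section{Examples and applications}\label{sec:examples}

In this section we determine which signature theories are state sums in dimensions $4k\geqslant8$. We then compare state sums with finite gauge theories and return to \eqref{eq:CL}.

\subsection{Signature theories}

Write $\sigma(M)$ for the signature. In dimension four, the Crane--Yetter model of a modular fusion category has partition function $\lambda^{\sigma(M)}\mu^{\chi(M)}$, where $\lambda$ is the root of unity given by the central charge \cite{CKY}. Its order can be arbitrarily large. This has no analogue in higher dimensions.

\begin{corollary}
Let $k\geqslant2$ and $\lambda,\mu\in\CC^\times$. The invariant $\lambda^{\sigma(M)}\mu^{\chi(M)}$ of closed oriented PL $4k$-manifolds is the partition function of a state sum model if and only if $\lambda^8=1$.
\end{corollary}

\begin{proof}
The manifolds $M_{E_8}$ and $\#_4(S^{2k}\times S^{2k})$ have the same Euler characteristic, and their signatures are $8$ and $0$. So Theorem~\ref{thm:E8}, with $N$ a point, gives $\lambda^8=1$.

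For the converse we use the well-known gauge theory of the Pontryagin square. Let $\mathcal A_j$ be the set of $\ZZ/2$-valued $2k$-cocycles on the $j$-simplex. Set $w=2^{(-1)^j}$ for $j<2k$, and $w=1$ for $2k\leqslant j<4k$. Set $w_\pm=\mathrm i^{\pm\mathcal P}$, where $\mathcal P$ is a $\ZZ/4$-valued cocycle on $K(\ZZ/2,2k)$ that represents the Pontryagin square.

On a ball, every boundary colouring extends. The number of extensions is cancelled by the weights $w$, since the relative cohomology vanishes in degrees at most $2k$. The phase depends neither on the extension nor on the triangulation, since $H^{2k}(S^{4k};\ZZ/2)=0$. So this is a state sum model. On a closed manifold with mod 2 Betti numbers $b_j$ its value is
\[
2^{\,b_0-b_1+\dots-b_{2k-1}}\sum_{a\in H^{2k}(M;\ZZ/2)}\mathrm i^{\mathcal P(a)[M]}\;=\;2^{\chi(M)/2}\,\mathrm e^{2\pi\mathrm i\,\sigma(M)/8},
\]
by Morita's formula \cite{Mor}. Tensor powers and Euler factors give all pairs $(\lambda,\mu)$ with $\lambda^8=1$.
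\end{proof}

\subsection{Finite gauge theories}

Let $n\geqslant8$, and let $\ell\geqslant7$ be a prime. Consider the finite gauge theory with a $\ZZ/\ell$-valued field $a$ of degree $n-8$ and action $a\cup p_2$. It is a TQFT of oriented smooth manifolds \cite{FHLT,RSP}. Its partition function $Z_\ell(M)$ is a positive multiple of
\[
\sum_{a\in H^{n-8}(M;\ZZ/\ell)}\exp\Big(\frac{2\pi\mathrm i}{\ell}\,(a\cup p_2(M))[M]\Big).
\]
By Poincar\'e duality, $Z_\ell(M)\neq0$ if and only if $p_2(M)$ vanishes modulo $\ell$.

\begin{corollary}\label{cor:gauge}
For every $n\geqslant8$, the theory $Z_\ell$ does not have the partition function of a state sum model, even after multiplication by an invertible TQFT.
\end{corollary}

\begin{proof}
Let $Q$ be the sum of 28 copies of $E_8$, and take $k=2$. Then $M_Q$ is a smooth almost parallelizable 8-manifold of signature 224 \cite{KM}. The signature theorem gives $p_2[M_Q]=1440=2^5\cdot3^2\cdot5$. Let $N=S^{n-8}$, or a point if $n=8$. Then $Z_\ell(N\times M_Q)=0$, while $Z_\ell(N\times M_{Q_0})\neq0$. An invertible factor does not change this. But by Theorem~\ref{thm:E8}, every state sum model takes the same value on these two manifolds.
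\end{proof}

\begin{example}
Let $r\geqslant8$ be even. The stable tangent bundle of the manifold $M_Q$ above is pulled back from a bundle $\xi$ over $S^8$ whose spherical fibration is trivial \cite{KM}. Let $E_j$ be the $S^r$-bundle over $S^8$ associated to $j\xi$. Each $E_j$ is homotopy equivalent to $S^8\times S^r$, and $p_2(E_j)$ is $1440\,j$ times a primitive class. So $Z_\ell(E_j)\neq0$ if and only if $\ell$ divides $j$, and finite gauge theories distinguish $E_7,E_{11},E_{13},\dots$ pairwise. By Theorem~\ref{thm:main}, there are infinitely many of these manifolds on which every state sum model is constant.
\end{example}

\begin{remark}\label{rem:CL}
A framing trivializes $p_2$. The framed theory underlying $Z_\ell$ is therefore the untwisted gauge theory, which is a basic example of a condensation of the trivial theory. The term $a\cup p_2$ describes a choice of $\SO(n)$-fixed point structure on it, compare \cite{FHLT,GJF}.

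The left-hand side of \eqref{eq:CL} is not constructed in \cite{CL} for $n>2$, so Corollary~\ref{cor:gauge} is a constraint on any construction of it. If that construction contains the finite gauge theories with their usual partition functions, then \eqref{eq:CL} fails for $G=\SO(n)$ and every $n\geqslant8$, already for the trivial theory. Allowing arbitrary invertible theories in place of Euler factors does not repair it.

One may instead \emph{define} Euler completion to be $S_G\circ T_G$, as \cite{CL} suggest in the unoriented case. Our results do not exclude \eqref{eq:CL} in that reading. They show that its right-hand side would then contain theories which no finite state sum computes.
\end{remark}

\begin{thebibliography}{FHLT}
\small
\bibitem[Bro]{Bro} W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.
\bibitem[BW]{BW} J.~Barrett and B.~Westbury, \emph{Invariants of piecewise-linear 3-manifolds}, Trans. Amer. Math. Soc. 348 (1996).
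\bibitem[Cas]{Cas} M.~R.~Casali, \emph{An equivalence criterion for PL-manifolds}, Rend. Sem. Mat. Univ. Politec. Torino 53 (1995).
\bibitem[CKY]{CKY} L.~Crane, L.~Kauffman and D.~Yetter, \emph{State-sum invariants of 4-manifolds I}, arXiv:hep-th/9409167.
\bibitem[CL]{CL} N.~Carqueville and T.~L\"uders, \emph{Orbifolds, higher dagger structures, and idempotents}, arXiv:2504.17764.
\bibitem[CRS]{CRS} N.~Carqueville, I.~Runkel and G.~Schaumann, \emph{Orbifolds of $n$-dimensional defect TQFTs}, Geom. Topol. 23 (2019).
\bibitem[Del]{Del} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).
\bibitem[DW]{DW} R.~Dijkgraaf and E.~Witten, \emph{Topological gauge theories and group cohomology}, Comm. Math. Phys. 129 (1990).
\bibitem[FHK]{FHK} M.~Fukuma, S.~Hosono and H.~Kawai, \emph{Lattice topological field theory in two dimensions}, Comm. Math. Phys. 161 (1994).
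\bibitem[FHLT]{FHLT} D.~Freed, M.~Hopkins, J.~Lurie and C.~Teleman, \emph{Topological quantum field theories from compact Lie groups}, arXiv:0905.0731.
\bibitem[GJF]{GJF} D.~Gaiotto and T.~Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.
\bibitem[GRW]{GRW} B.~Gripaios and O.~Randal-Williams, \emph{TQFTs do not detect the Milnor sphere}, arXiv:2601.20828.
\bibitem[Jam]{Jam} I.~M.~James, \emph{Reduced product spaces}, Ann. of Math. 62 (1955).
\bibitem[KM]{KM} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. 77 (1963).
\bibitem[Kre]{Kre} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[Mil]{Mil} R.~J.~Milgram, \emph{Unstable homotopy from the stable point of view}, Lecture Notes in Math. 368, Springer, 1974.
\bibitem[Mor]{Mor} S.~Morita, \emph{On the Pontrjagin square and the signature}, J. Fac. Sci. Univ. Tokyo Sect. IA 18 (1971).
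\bibitem[Nov]{Nov} K.~Novey, \emph{Failure of ordinary TQFTs to distinguish homotopy type}, arXiv:2610.05480.
\bibitem[OM]{OM} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.
\bibitem[Reu]{Reu} D.~Reutter, \emph{Semisimple four-dimensional topological field theories cannot detect exotic smooth structure}, J. Topol. 16 (2023).
\bibitem[RSP]{RSP} D.~Reutter and C.~Schommer-Pries, \emph{Semisimple field theories detect stable diffeomorphism}, arXiv:2206.10031.
\bibitem[Saw]{Saw} S.~Sawin, \emph{Direct sum decompositions and indecomposable TQFTs}, J. Math. Phys. 36 (1995).
\bibitem[TV]{TV} V.~Turaev and O.~Viro, \emph{State sum invariants of 3-manifolds and quantum $6j$-symbols}, Topology 31 (1992).
\bibitem[Wal]{Wal} C.~T.~C.~Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. 75 (1962).
\bibitem[Yet]{Yet} D.~Yetter, \emph{TQFT's from homotopy 2-types}, J. Knot Theory Ramifications 2 (1993).
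\end{thebibliography}

\end{document}
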